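\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{THEOREM}
\newtheorem{lem}{LEMMA}

\newcommand{\Ee}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\Nn}{{\mathcal N}}
\newcommand{\Pp}{{\mathcal P}}
\newcommand{\Qq}{{\mathcal Q}}
\newcommand{\Rr}{{\mathcal R}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\eps}{\epsilon}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand\infspec{{\rm inf\, spec\,}}

\begin{document}

\title{The effective mass and the Lamb shift at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The effective mass of a particle coupled to a Bose field can be read off from its energy-momentum relation, or from its binding energy in a slowly varying potential. Lieb and Seiringer showed that the two agree under spectral hypotheses that hold for the polaron. We prove the equality without these hypotheses, for all fields obeying Landau's condition on the dispersion relation and at any coupling. We also prove that the mass exists and is finite. The massless Nelson model and spinless nonrelativistic QED are included, with no infrared cut-off. For QED we find the first correction to the equality as well: at every value of the fine structure constant it is given by a kinetic $p^4$ term and by Bethe's formula for the Lamb shift, evaluated with the fully dressed mass.
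\end{abstract}

\section{Introduction}

Bethe's calculation of the Lamb shift \cite{Be} rests on two ideas. The main effect of the radiation field on a weakly bound electron is to replace its bare mass by the mass $M$ of the free, dressed electron. What is left over comes from soft photons, and can be computed as if they were coupled to a structureless particle of mass $M$. Neither idea refers to the size of the coupling constant $\alpha$. What should matter is only that the binding is weak. In this paper we prove both statements for all $\alpha$.

Lieb and Seiringer \cite{LS} made the first statement precise. They compared $M$ with a mass $\widetilde M$ defined by the ground state energy in the potential $\lambda^2V(\lambda x)$ as $\lambda\to0$ (see also \cite{LL}). They proved $M=\widetilde M$ for linearly coupled models under two hypotheses: the energy $E(P)$ at total momentum $P$ has a quadratic expansion and obeys a global lower bound, and for small $P$ there is a unique ground state, continuous in $P$. Both hold for the Fr\"ohlich polaron. In QED the second one fails, because a moving electron binds infinitely many photons \cite{HH}. It is suggested in \cite{LS} that a $P$-dependent infrared cut-off would overcome this, given enough control of the cut-off ground states. The corrections for $\lambda>0$ are posed there as an open problem.

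For QED at small $\alpha$ much is known. The mass $M$ was constructed in \cite{BCFS,Ch,FP}, and it governs the motion in slowly varying potentials \cite{BCFFS}. Hainzl and Seiringer \cite{HaS} computed the binding energy to first order in $\alpha$ and recovered Bethe's formula for weak binding. An expansion of the binding energy of hydrogen up to order $\alpha^5\ln\alpha$ is given in \cite{BCVV}. For arbitrary $\alpha$, the spinless model has a unique ground state at $P=0$ \cite{HSi,Hi}. Futakuchi \cite{Fu} has recently obtained lower bounds on $M$, defined through a $\limsup$, and records both its finiteness for all $\alpha$ and its relation to the binding energy as open.

Theorem~\ref{t1} below shows that $M$ exists, is finite and equals $\widetilde M$, under explicit conditions on the coupling functions alone. Theorem~\ref{t2} gives the next term in the energy for QED. Our particle has no spin; we comment on this in Section~\ref{sec:end}.

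\section{Definition of the Problem and Main Results}

Let $\F$ be the bosonic Fock space over $L^2(\R^d;\C^n)$, with vacuum $\Omega$. The polarization index is suppressed, and $\int dk$ includes the sum over it. We write $\phi(f)=a^\dagger(f)+a(f)$, and denote by $H_f$, $P_f$ and $\Nn$ the second quantizations of $\omega(k)$, $k$ and $1$. With $p=-i\nabla_x$ and bare mass $1/2$, the Hamiltonian on $L^2(\R^d)\otimes\F$ is
$$
H=\big(p+\phi(ge^{-ikx})\big)^2+H_f+\phi(ve^{-ikx}).
$$
Our assumptions on the measurable functions $\omega$, $v$ and $g$ are the following.
\begin{enumerate}
\item[(A)] $\omega$ and $v$ are real and even, $g$ is $\R^d$-valued and odd, and
\begin{equation}\label{int}
\int\Big(1+\frac1{\omega(k)}\Big)\Big(|g(k)|^2+\frac{v(k)^2}{1+k^2}\Big)dk<\infty .
\end{equation}
\item[(B)] (Landau's condition) $\omega(k)\geq c_0\min\{|k|,1\}$ for some $c_0>0$.
\end{enumerate}
The models of \cite{LS} have $g=0$. In that case a phase of $v$ can be absorbed into $a_k$. The assumptions hold for the Fr\"ohlich polaron and, with an ultraviolet cut-off, for the massless Nelson model and for QED.

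Conjugation with $e^{ixP_f}$ does not change $x$, and turns $H$ into $H_p$, where
$$
H_P=\big(P-P_f+\phi(g)\big)^2+H_f+\phi(v)
$$
acts on $\F$. We always work in this representation, in which $p$ is the total momentum. All Hamiltonians are defined as quadratic forms. Let
$$
E(P)=\infspec H_P,\qquad E_V(\lambda)=\infspec\big(H+\lambda^2V(\lambda x)\big).
$$

\begin{thm}\label{t1}
Assume {\rm (A)} and {\rm (B)}. There is a finite, positive definite matrix $M$ such that
\begin{equation}\label{dyn}
E(P)=E(0)+\tfrac12P\cdot M^{-1}P+o(P^2)\qquad\text{as }P\to0 .
\end{equation}
For every real $V$ such that $|V|$ is infinitesimally form bounded by $p^2$,
\begin{equation}\label{stat}
\boxed{\ \lim_{\lambda\to0}\frac{E_V(\lambda)-E(0)}{\lambda^2}=\infspec\big(\tfrac12p\cdot M^{-1}p+V\big)\ }
\end{equation}
\end{thm}

For rotation invariant models $M$ is a number, and (\ref{stat}) is the identity $M=\widetilde M$ of \cite{LS}, now including Coulomb potentials.

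Condition (B) is sharp in the following sense. Let $d\ge2$, and let $\omega\geq0$ be continuous and radial, with $\omega(k_n)/\min\{|k_n|,1\}\to0$ along some sequence. Any $P$ is a sum of at most $2+|P|/|k_n|$ vectors of length $|k_n|$. Already for $g=v=0$ we then have $E(P)\equiv0$, so that $M=\infty$, while $\widetilde M=1/2$.

Our second theorem concerns QED, i.e., the Pauli--Fierz model. Here $d=3$, $n=2$ and
\begin{equation}\label{qed}
\omega(k)=|k|,\qquad v=0,\qquad g(k)=\frac{\sqrt\alpha}{2\pi}\,\frac{\varepsilon(k)}{|k|^{1/2}}\,1_{|k|\leq\Lambda}.
\end{equation}
The two transverse polarization vectors $\varepsilon(k)$ are chosen to be odd in $k$.

\begin{thm}\label{t2}
Consider the model (\ref{qed}) with any $\alpha>0$ and $\Lambda>0$. Then $E(P)$ has an asymptotic expansion to all orders in $P^2$,
$$
E(P)\sim E(0)+\frac{P^2}{2M}+\beta|P|^4+\dots
$$
Moreover, there is a constant $\Lambda_*>0$, depending only on $\alpha$ and $\Lambda$, with the following property. Let $V=-|x|^{-1}*\rho$ for a finite signed measure $\rho$. Suppose that $h=p^2/2M+V$ has ground state energy $\Ee<0$, with normalized ground state $\psi$. Then, for every $\eta<1/10$,
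\begin{align}\label{bethe}
E_V(\lambda)&=E(0)+\lambda^2\Ee+\lambda^4\beta\,\|p^2\psi\|^2\\
&\quad+\frac{2\alpha\lambda^4}{3\pi M^2}\sum_{j=1}^3\Big\langle p_j\psi\Big|(h-\Ee)\ln\frac{\Lambda_*}{\lambda^2(h-\Ee)}\,p_j\psi\Big\rangle+O(\lambda^{4+\eta}).\nonumber
\end{align}
\end{thm}

Thus, to this order, the structure of the dressed electron enters the binding energy only through $M$, $\beta$ and $\Lambda_*$. For $V=-1/|x|$ we have $\lambda^2V(\lambda x)=-\lambda/|x|$, so $\lambda$ is the usual $Z\alpha$, and (\ref{bethe}) gives
$$
E_V(\lambda)=E(0)-\frac{M\lambda^2}2+\frac{4\alpha M}{3\pi}\,\lambda^4\ln\frac1{\lambda^2}+O(\lambda^4).
$$
The familiar coefficient of the logarithm is therefore exact in $\alpha$.

Section~\ref{sec:pre} contains two basic inequalities. We prove (\ref{dyn}) in Section~\ref{sec:fin}, and (\ref{stat}) in Sections~\ref{sec:geq} and~\ref{sec:leq}. Theorem~\ref{t2} is proved in Sections~\ref{sec:shell} and~\ref{sec:lamb}. Throughout, $c$ and $C$ are positive constants that may depend on the model and on $V$, but not on $P$, $\lambda$ or the infrared cut-off.

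\section{Positivity and Soft Modes}\label{sec:pre}

Let $F_P=(P-P_f)^2+H_f+1$, with form domain $\Qq$. The operator $\phi(g)$ is bounded relative to $(H_f+1)^{1/2}$. So is the part of $\phi(v)$ with $|k|$ bounded. For the part with large $|k|$ one uses Schwarz's inequality and the identity $a(v)=\sum_j[P_j-P_{f,j},a(k_jv/k^2)]$ of Lieb and Yamazaki \cite{LY}. Hence $\phi(v)$ is infinitesimally form bounded by $F_P$, and
\begin{equation}\label{form}
C^{-1}F_P\leq H_P+C\leq CF_P .
\end{equation}
This is uniform in $P$ and under restriction of $g$ and $v$ to subsets. By the same bounds, $F_P^{-1/2}H_PF_P^{-1/2}$ is norm continuous in $(g,v)$ for the norm in (\ref{int}), uniformly in $P$.

We may assume that
\begin{equation}\label{v0}
v(k)=0\quad\text{for }|k|<1 .
\end{equation}
To see this, conjugate with the dressing transformation $\exp(a^\dagger(f)-a(f))$, where $f=-1_{s<|k|<1}\,v/\omega$ (cf.\ \cite{Ne}). It commutes with $x$ and $p$. On the set $s<|k|<1$ it replaces $(g,v)$ by $(g+kv/\omega,0)$, and it adds the constant $-\int\omega f^2$. All other constants vanish by parity. By (B), the new coupling functions converge in the norm (\ref{int}) as $s\to0$. The limiting model satisfies (A), (B) and (\ref{v0}), and has the same $E(P)$ and $E_V(\lambda)$ up to a common constant.

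Write $\delta(P)=E(P)-E(0)$. In the next lemma, the bound $\delta\geq0$ and the uniqueness go back to Gross \cite{Gr}, and to Hiroshima \cite{Hi} for QED. For polaron-type models with completely monotone couplings, the upper bound follows from the concavity of $E$ in $P^2$ \cite{Po1,Po2}.

\begin{lem}\label{l:pos}
For all $P$ and all integers $m\geq1$ we have $0\leq\delta(mP)\leq m^2\delta(P)$. Up to a factor, $H_0$ has at most one ground state.
\end{lem}

\begin{proof}
Identify $\F$ with $L^2$ of a Gaussian probability space, in such a way that $\Omega=1$ and $\phi(f)$ is a multiplication operator whenever $f(-k)=\overline{f(k)}$ (see \cite{Si}). Since $\omega$ is even, $H_f$ generates a stationary Ornstein--Uhlenbeck process $X_t$, and
\begin{equation}\label{q1}
\langle\xi|H_f\xi\rangle=\lim_{t\to0}(2t)^{-1}\,\mathbb E\,|\xi(X_t)-\xi(X_0)|^2 .
\end{equation}
Fix $j$, and let
$$
U_y=e^{a^\dagger(f_y)-a(f_y)}e^{-iyP_{f,j}},\qquad f_y(k)=(1-e^{-iyk_j})\,g_j(k)/k_j .
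$$
Since $g$ is odd, $f_y(-k)=\overline{f_y(k)}$. The two factors of $U_y$ are therefore induced by a shift and a rotation of the Gaussian space. Thus $U_y$ is composition with a point transformation, followed by multiplication by a positive function. For $\xi$ in the form domain of $H_f$,
\begin{equation}\label{q2}
\big\|\big(P_j-P_{f,j}+\phi(g_j)\big)\xi\big\|^2=\lim_{y\to0}y^{-2}\|e^{iyP_j}U_y\xi-\xi\|^2,
\end{equation}
and the limit is infinite if $\xi$ is not in the domain of $P_{f,j}$.

For $z\in\C$ put $z_m=|z|e^{im\arg z}$, so that $z_0=|z|$. Since $1-\cos m\theta\leq m^2(1-\cos\theta)$,
$$
|z_0-w_0|\leq|z-w|,\qquad|z_m-w_m|^2+(m^2-1)|z_0-w_0|^2\leq m^2|z-w|^2 .
$$
Insert this into (\ref{q1}) and (\ref{q2}), using $(e^{iyP_j}U_y\xi)_m=e^{iymP_j}U_y\xi_m$. It follows first that $\xi_m\in\Qq$ if $\xi\in\Qq$. The expectation of $\phi(v)$ is the same for all $\xi_m$; this is clear for $v\in L^2$ and follows in general by continuity. Hence
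\begin{gather*}
\langle\xi_0|H_0\xi_0\rangle\leq\langle\xi|H_P\xi\rangle,\\
\langle\xi_m|H_{mP}\xi_m\rangle+(m^2-1)\langle\xi_0|H_0\xi_0\rangle\leq m^2\langle\xi|H_P\xi\rangle .
\end{gather*}
As $\|\xi_m\|=\|\xi\|$, this proves the inequalities for $\delta$.

The form $H_0$ is real, so $e^{-tH_0}$ preserves positivity by the Beurling--Deny criterion. Let $\xi\geq0$ be a ground state and $S=\{\xi>0\}$. The semigroup preserves the functions bounded by a multiple of $\xi$, and hence $L^2(S)$. Thus $1_S$ commutes with $H_0$, and $1_S\Omega\in\Qq$. Apply the chain rule $a_kG(1_S)=G'(1_S)\,a_k1_S$ to a smooth $G$ that fixes $0$ and $1$ and has $G'(0)=G'(1)=0$. It shows that $1_S$ is constant, so $\xi>0$ almost everywhere. For a real ground state $\xi$, the functions $|\xi|\pm\xi$ are ground states or zero. Hence $\xi$ has a strict sign, and two such states cannot be orthogonal.
\end{proof}

We shall use the bound $\delta\geq0$ for all momenta at once, as is also done in \cite{Fu}. Call
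$$
K_Q=K+Q\cdot J+Q^2,\qquad Q\in\R^d,
$$
a \emph{positive family} if $K_Q\geq0$ for all $Q$, and put $J_Q=J+2Q$. One example is $K_Q=H_{P+Q}-E(0)$. Another is $H_{p+Q}+V(x)$ minus its ground state energy, since a shift of $p$ is a unitary transformation. For unit vectors $u\in\R^d$ and $s>0$, positivity gives
\begin{equation}\label{vel}
\pm u\cdot J_Q\leq s^{-1/2}(K_Q+s),\qquad K_{Q+k}\leq2K_Q+2k^2 .
\end{equation}
Optimizing over $s$, we see that $\langle K_Q\rangle^{1/2}$ is $1$-Lipschitz in $Q$ in every normalized state. In particular, $\delta(P)\leq P^2$.

Suppose now that $K\geq b^2$, where $0\leq b\leq b_0=\min\{1,c_0/4\}$. The Lipschitz bound gives
\begin{equation}\label{landau}
K_{-k}-b^2\geq-2b\min\{|k|,1\}\geq-w/2\qquad\text{if }w\geq c_0\min\{|k|,1\}.
\end{equation}
By (B) and subadditivity, this applies when $k$ and $w$ are the total momentum and energy of any number of bosons. Next, if $X=K_{Q-k}-b^2+w\geq w/2>0$ and $k^2\leq w/c_0$, then
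\begin{equation}\label{key}
\|X^{-1/2}u\cdot(J_Q-k)\xi\|\leq Cw^{-1/2}\|(K_Q+w+b^2)^{1/2}\xi\| .
\end{equation}
Indeed, apply (\ref{vel}) to $J_Q-k=J_{Q-k/2}$ with $s=w+b^2$. The operators $K_Q+s$, $K_{Q-k/2}+s$ and $K_{Q-k}+s$ are comparable, and the last one equals $X+2b^2\leq4(s/w)X$.

We couple such a family to a set $S\subset\{\omega<\sigma\}$ of additional modes, with $\sigma$ small. Let $H_S$ and $P_S$ be their energy and momentum, $A=\phi(1_Sg)$, and $\mu^2=\int_S|g|^2/\omega$. Note that $\mu\to0$ as $\sigma\to0$. The coupled operator is $b^2+L^0+W$, where $W=W_1+W_2$ and
$$
L^0=K_{-P_S}-b^2+H_S,\qquad W_1=\tfrac12\big(A\cdot J_{-P_S}+J_{-P_S}\cdot A\big),\qquad W_2=A^2 .
$$

\begin{lem}\label{l:soft}
We have $L^0\geq H_S/2$, $W_2\leq C\mu^2(L^0+\sigma)$ and, in every state,
$$
|\langle W_1\rangle|\leq C\mu\,\langle L^0\rangle^{1/2}\langle L^0+\sigma+b^2\rangle^{1/2}.
$$
In particular, $\pm W\leq\frac12L^0+C\mu^2(\sigma+b^2)$ for small $\sigma$.
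\end{lem}

\begin{proof}
The first claim is (\ref{landau}), and the second follows from $A^2\leq4\mu^2H_S+2\mu^2\sigma$. Next,
$$
\langle\xi|W_1\xi\rangle=2\,\re\int_S\langle a_k\xi|g(k)\cdot(J_{-P_S}-k)\xi\rangle\,dk .
$$
Apply (\ref{key}) with $Q=-P_S$ and $w=H_S+\omega(k)$. Since
$$
w^{-1/2}X^{1/2}a_k\xi=a_kH_S^{-1/2}(L^0)^{1/2}\xi ,
$$
with $H_S^{-1/2}$ set to zero on the vacuum, the integrand is bounded by
$$
C|g(k)|\,\|a_kH_S^{-1/2}(L^0)^{1/2}\xi\|\,\|(L^0+\sigma+b^2)^{1/2}\xi\| .
$$
Now use Schwarz's inequality and $\int_S\omega\,a_k^\dagger a_k\,dk=H_S$.
\end{proof}

Let $H_P^\sigma$ be the Hamiltonian that contains only the modes with $\omega\geq\sigma$. It acts on their Fock space $\F_\sigma\subset\F$. In $H_P^\sigma$ we also set $v=0$ outside a ball, whose radius tends to infinity so fast that this changes the form by at most $\sigma^3F_P$. Define $E_\sigma$ and $\delta_\sigma$ accordingly. Lemma~\ref{l:pos} holds for these models too. We apply Lemma~\ref{l:soft} to $K=H_P^\sigma-E_\sigma(0)$ and $S=\{\omega<\sigma\}$. The choice $b^2=\delta_\sigma(P)$ gives, as $\sigma\to0$,
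\begin{equation}\label{cmp1}
|E(P)-E_\sigma(P)|\leq o(1)\,(\sigma+P^2)\qquad\text{for }|P|\leq b_0 .
\end{equation}
For the choice $b=0$, (\ref{landau}) shows that $\infspec L^0$ lies between $\min\{\delta_\sigma(P),b_0^2\}$ and $\delta_\sigma(P)$. Hence, uniformly in $P\in\R^d$,
\begin{equation}\label{cmp2}
\tfrac13\min\{\delta_\sigma(P),b_0^2\}-o(\sigma)\leq\delta(P)\leq2\delta_\sigma(P)+o(\sigma).
\end{equation}

\section{$M<\infty$}\label{sec:fin}

The following lemma replaces the continuity of ground states assumed in \cite{LS}. Its proof uses the pull-through formula \cite{Fr}. Compactness arguments of this type were used in \cite{HSi,HHS} to construct ground states at any coupling.

\begin{lem}\label{l:cpt}
Let $\sigma_n$ and $\eps_n$ be positive and tend to zero, and let $\delta_{\sigma_n}(P_n)\leq C\sigma_n$. Let $\Psi_n$ be a unit vector in the spectral subspace of $H^{\sigma_n}_{P_n}-E_{\sigma_n}(P_n)$ for the interval $[0,\eps_n\sigma_n]$. Then
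\begin{equation}\label{almost}
\langle\Psi_n|H_{P_n}\Psi_n\rangle=E_{\sigma_n}(P_n)+o(\sigma_n).
\end{equation}
Along a subsequence, $P_n\to P$ and $\Psi_n\to\Psi$ in norm, where $H_P\Psi=E(0)\Psi$.
\end{lem}

\begin{proof}
In the vacuum of the soft modes, $\langle W\rangle=\int_S|g|^2\leq\mu^2\sigma_n$. This gives (\ref{almost}).

We drop the index $n$. Put $K=H_P^\sigma-E_\sigma(0)$, $b^2=\delta_\sigma(P)$ and $L=K-b^2$, and call the spectral subspace $\mathcal X$. Let $\nu$ be the norm of $\Nn^{1/2}$ on $\mathcal X$. It is finite because $\sigma\Nn\leq H_f$ on $\F_\sigma$. By (\ref{landau}), $R_k=(K_{-k}-b^2+\omega(k))^{-1}$ has norm at most $2/\omega(k)$. For a unit vector $\Psi\in\mathcal X$ and $\omega(k)\geq\sigma$, the commutation relations give
\begin{equation}\label{pull}
a_k\Psi=R_ka_kL\Psi-\Xi(k),\qquad\Xi(k)=R_k\big(g(k)\cdot(J-k)+v(k)\big)\Psi .
\end{equation}
To justify this in the sense of forms we need $a_k\Psi\in\Qq$. Let $G=\min\{\Nn,\ell\}^{1/2}$. Its commutators with $\phi(g)$ and the truncated $\phi(v)$ are bounded uniformly in $\ell$, and so is $\langle G^2\Psi|L\Psi\rangle$. Moving one factor $G$ to the right shows that $G\Psi$ is bounded in $\Qq$ as $\ell\to\infty$. Thus $\Nn^{1/2}\Psi\in\Qq$, which suffices.

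For $|k|<1$ we use (\ref{v0}) and (\ref{key}). Since $\langle\Psi|K\Psi\rangle+b^2\leq C\sigma\leq C\omega(k)$, we get $\|\Xi(k)\|\leq C|g|\,\omega^{-1/2}$. For $|k|\geq1$, both $J\Psi$ and $R_kJ_{-k}$ are uniformly bounded, by (\ref{form}). Since $2(J-k)=J+J_{-k}$ and $2k=J-J_{-k}$, we get $\|\Xi(k)\|\leq C(|g|+|v|/|k|)$ there. So $\|\Xi(k)\|$ is dominated by an $L^2$ function that does not depend on $n$.

Since $L\Psi\in\mathcal X$ and $\|L\Psi\|\leq\eps\sigma$, the first term in (\ref{pull}) has norm at most $2\eps\nu$ in $L^2(dk;\F)$. Hence $\nu\leq C+2\eps\nu$. It follows that $\nu$ is bounded and that this term tends to zero.

Consider the set where $|k|$, $\omega$, $1/\omega$, $|g|$ and $|v|$ are at most $\ell$. On it, the resolvent identity shows that $\Xi(k)$ is a Lipschitz function of $(k,\omega(k),g(k),v(k))$, uniformly for large $n$. Partition the set into finitely many pieces on which these quantities are almost constant. Let $q$ be the projection onto the corresponding step functions. For large $\ell$ and a fine partition,
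$$
\limsup_n\,\langle\Psi_n|d\Gamma(1-q)\Psi_n\rangle=\limsup_n\|(1-q)\Xi_n\|^2_{L^2(dk;\F)}
$$
is as small as we please. Since $1-\Gamma(q)\leq d\Gamma(1-q)$ and $\langle\Psi_n|\Nn\Psi_n\rangle\leq C$, the sequence $\Psi_n$ is relatively compact.

Pass to a convergent subsequence. The distributions of $P_f$ in the states $\Psi_n$ are then tight, while $\|(P_n-P_f)\Psi_n\|\leq C$ by (\ref{form}). Hence $P_n$ is bounded. The last claim follows from (\ref{almost}), (\ref{vel}) and the lower semicontinuity of the form $H_P$.
\end{proof}

Take $P_n=0$. We see that $H_0$, after the reduction (\ref{v0}), has a normalized ground state $\Phi$. It is unique by Lemma~\ref{l:pos}. Moreover, for small $\sigma$,
\begin{equation}\label{gap}
E_\sigma(0)\text{ is a simple eigenvalue of $H_0^\sigma$, with a gap of at least }c\sigma .
\end{equation}
Otherwise the lemma would produce two orthogonal ground states of $H_0$.

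Next, $\liminf_{|P|\to\infty}\delta(P)>0$. Indeed, if $\delta(P_n)\to0$, then by (\ref{cmp2}) the lemma applies with $\sigma_n=\delta(P_n)+1/n$, so $P_n$ has a bounded subsequence. Thus $\delta(P)\geq c$ for $|P|\geq P_0$, say. For smaller $P$ we use Lemma~\ref{l:pos} with $m=\lceil P_0/|P|\rceil$. This gives
\begin{equation}\label{low}
\delta(P)\geq c\min\{P^2,1\}\qquad\text{for all }P .
\end{equation}

It remains to identify $M$. Let $K_P=H_P-E(0)=K+P\cdot J+P^2$. Letting $s\to0$ in the sesquilinear form of (\ref{vel}), we get $|\langle J_j\Phi|\xi\rangle|\leq\|K^{1/2}\xi\|$. Hence $\langle J_j\Phi|\xi\rangle=\langle\zeta_j|K^{1/2}\xi\rangle$ for some $\zeta_j$ in the closure of the range of $K^{1/2}$. Define the real symmetric matrix $D$ by
$$
P\cdot DP=P^2-\|P\cdot\zeta\|^2 .
$$
This is the expression suggested by second order perturbation theory (cf.\ \cite{HiS}). For $\xi\in\Qq$,
\begin{align}\label{square}
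\langle\Phi+\xi|K_P(\Phi+\xi)\rangle&=P\cdot DP+\|K^{1/2}\xi+P\cdot\zeta\|^2\\
&\quad+\langle\xi|P\cdot J\xi\rangle+P^2\big(\|\Phi+\xi\|^2-1\big).\nonumber
\end{align}
Choose $\xi=-\sum_jP_j\xi_j$ with $K^{1/2}\xi_j$ close to $\zeta_j$. This shows $\delta(P)\leq P\cdot DP+o(P^2)$.

Conversely, let $P_n\to0$ and apply Lemma~\ref{l:cpt} with $\sigma_n=P_n^2$. Along a subsequence, and up to a phase, $\Psi_n=\Phi+\xi$ with $\|\xi\|\to0$. By (\ref{cmp1}) and (\ref{almost}), the left side of (\ref{square}) is $\delta(P_n)+o(P_n^2)$. By (\ref{vel}),
$$
|\langle\xi|P\cdot J\xi\rangle|\leq2|P|\,\|\xi\|\,\|K^{1/2}\xi\|\leq C\|\xi\|\big(P^2+\|K^{1/2}\xi+P\cdot\zeta\|^2\big).
$$
Hence $\delta(P_n)\geq P_n\cdot DP_n-o(P_n^2)$. By (\ref{low}), $D$ is positive definite. This proves (\ref{dyn}) with $M=(2D)^{-1}$.

\section{$M\geq\widetilde M$}\label{sec:geq}

With (\ref{dyn}) and (\ref{low}) available, we can follow the localization argument of \cite{LS}, adapted to unbounded $V$. By scaling,
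$$
\lambda^{-2}\big(E_V(\lambda)-E(0)\big)=\infspec(T+V),\qquad T=\lambda^{-2}K_{\lambda p}.
$$
First, for every $\eps>0$ and uniformly in $\lambda$,
\begin{equation}\label{Vb}
|V|\leq\eps T+C_\eps .
\end{equation}
By Schwarz's inequality, it is enough to check this separately on the subspaces $|\lambda p|\leq1$ and $|\lambda p|>1$. On the first, $p^2\leq CT$ by (\ref{low}). On the second, $(p-P_f/\lambda)^2\leq CT$ by (\ref{form}) and (\ref{low}). This suffices, since the bound $|V|\leq\eps p^2+C_\eps$ is invariant under shifts of $p$.

Let $1_<$ and $1_>$ be the projections onto $|p|\leq\lambda^{-1/2}$ and its complement. Then
$$
V\geq1_<(V-\eps|V|)1_<-(1+\eps^{-1})1_>|V|1_> .
$$
For small $\lambda$, (\ref{dyn}), (\ref{low}) and (\ref{Vb}) therefore give
\begin{equation}\label{split}
T+V\geq1_<\big((1-\eps)\,p\cdot Dp+V-\eps|V|\big)1_<+\big(c/\lambda-C_\eps\big)1_> .
\end{equation}
Letting $\lambda\to0$ and then $\eps\to0$ yields the lower bound in (\ref{stat}).

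\section{$M\leq\widetilde M$}\label{sec:leq}

Let $f$ be a normalized Schwartz function and $\xi_j\in\Qq$. As a trial state we take
$$
\Psi=f\otimes\Phi-\lambda\sum_jp_jf\otimes\xi_j .
$$
It converges to $f\otimes\Phi$ in $H^1(\R^d;\F)$. By (\ref{square}), $\langle\Psi|(T+V)\Psi\rangle$ converges to
$$
\langle f|(p\cdot Dp+V)f\rangle+\int|\hat f(p)|^2\Big\|\sum_jp_j(K^{1/2}\xi_j-\zeta_j)\Big\|^2dp .
$$
The last term can be made arbitrarily small. Minimizing over $f$ completes the proof of Theorem~\ref{t1}.

\section{The Mass Shell near $P=0$}\label{sec:shell}

From now on the model is (\ref{qed}), so $D=1/2M$ is a number and $\mu^2\leq C\sigma$. With $\kappa=2\alpha/3\pi$ and $F$ supported in $[0,\Lambda]$,
\begin{equation}\label{ang}
\int g_i(k)g_j(k)F(|k|)\,dk=\kappa\,\delta_{ij}\int F(\omega)\,\omega\,d\omega .
\end{equation}

The gap (\ref{gap}) makes the ground state of $H_P^\sigma$ analytic for $|P|\ll\sigma^{1/2}$. We need a much larger domain. We obtain it by adding the soft photons in stages, as in Pizzo's method \cite{Pi}; see \cite{AH,DP} for regularity results in the weakly coupled Nelson model. Here no small coupling constant is needed, because the following form of the two-constants theorem transfers estimates from real to complex $P$.

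\begin{lem}\label{l:two}
Fix $N,\eps>0$. Let $F$ be analytic in the ball $|P|<r$ of $\C^3$, with values in a Banach space. Suppose that $\|F\|\leq\sigma^{-N}$ in the ball, and $\|F\|\leq1$ at its real points. If $\sigma$ is small, depending only on $N$ and $\eps$, then $\|F(P)\|\leq2$ for $|P|<r\sigma^\eps$.
\end{lem}

\begin{proof}
The function $\ln\|F(\re P+z\,\im P)\|$ is subharmonic in the upper half of the disc $|z|<\sigma^{-\eps}/2$, and nonpositive on the diameter. Seen from $z=i$, the arc has harmonic measure $O(\sigma^\eps)$. Hence $\ln\|F(P)\|\leq CN\sigma^\eps\ln(1/\sigma)$.
\end{proof}

\begin{lem}\label{l:an}
Let $0<\gamma\leq3/4$. There are $c,N>0$ such that the following holds for small $\sigma$ and complex $|P|<\sigma^\gamma$. The operator $H_P^\sigma$ has an algebraically simple eigenvalue $E_\sigma(P)$, analytic in $P$, with $\nabla E_\sigma=o(1)$ uniformly as $\sigma\to0$. Moreover,
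$$
\|(H_P^\sigma-E_\sigma(P)+z)^{-1}\|\leq\sigma^{-N}/|z|\qquad\text{for }z\neq0,\ \re z\geq-c\sigma .
$$
In particular, for real $P$ this eigenvalue is the ground state energy, and the gap is at least $c\sigma$.
\end{lem}

\begin{proof}
Call a quantity \emph{tame} if it is bounded by a power of $1/\sigma$. Choose $c_1\leq1/8$ so that the gap in (\ref{gap}) is at least $8c_1\sigma$, and let
$$
\mathcal Z=\{z:\ \re z\geq-4c_1\sigma,\ c_1\sigma\leq|z|\leq1\}.
$$

\emph{Step 1.} It suffices to find an analytic function $\widetilde E$ on $|P|<2\sigma^\gamma$, with $\widetilde E(0)=E_\sigma(0)+o(\sigma)$ and $\nabla\widetilde E=o(1)$, such that $(H_P^\sigma-\widetilde E(P)+z)^{-1}$ is tame for $z\in\mathcal Z$.

Indeed, the Riesz projection for the circle $|z|=c_1\sigma$ is then analytic in $P$. It has rank one at $P=0$, and hence everywhere. Its eigenvalue satisfies $|E_\sigma-\widetilde E|<c_1\sigma$, so $\nabla E_\sigma=o(1)$ for $|P|<\sigma^\gamma$ by Cauchy's estimate. Inside the circle, the resolvent bound follows from the maximum principle, after removal of the simple pole. For $|z|>1$ it holds because, by (\ref{vel}), the numerical range of $H_P^\sigma-E_\sigma(0)+2|\im P|^2$ lies in the sector $|\arg|\leq\pi/4$.

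For $\gamma=3/4$ we can take $\widetilde E=E_\sigma(0)$. By (\ref{vel}), $H_P^\sigma-H_0^\sigma$ has form bound $O(\sigma^{1/4})$ relative to $H_0^\sigma-E_\sigma(0)+\sigma$, so the Neumann series converges. We shall show that the lemma for $\gamma$ implies the lemma for $\gamma'$, where $1/\gamma'=1/\gamma+1/3$. Any exponent is then reached in finitely many steps.

\emph{Step 2.} Define $\tau$ by $\sigma=\tau^{1+\gamma/2}$, and let $r=\tau^\gamma$ and $|P|<r/2$. We take $\widetilde E=E_\tau$. By Lemma~\ref{l:soft}, $E_\tau(0)-E_\sigma(0)=O(\tau^2)=o(\sigma)$. With $S=\{\sigma\leq|k|<\tau\}$,
$$
H_P^\sigma-E_\tau(P)=L^0(P)+W(P),\qquad L^0(P)=H^\tau_{P-P_S}-E_\tau(P)+H_S .
$$
We claim that $R^0=(L^0(P)+z)^{-1}$ is tame for $z\in\mathcal Z$. Fix the values $k$ of $P_S$ and $w$ of $H_S$. Then $|k|\leq w$, and either $w=0$ or $w\geq\sigma$. If $w<r/2$, then
$$
L^0(P)+z=H^\tau_{P-k}-E_\tau(P-k)+z',\qquad z'=z+(1+o(1))w .
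$$
Here $|z'|\geq c_1\sigma$ and $\re z'\geq-\sigma/2$, so the induction hypothesis applies. If $w\geq r/2$, the real part of $L^0(P)+z$ is at least $w-o(r)\geq r/4$. This proves the claim.

Let $Y=(L^0(0)+1)^{1/2}$. The real part of $L^0(P)+z+1$ is at least $Y^2/2$. By the resolvent identity, $YR^0Y$ is tame as well. Since $Y^{-1}W(P)Y^{-1}$ is bounded, the analytic function
$$
G(P)=YR^0W(P)Y^{-1}
$$
is tame.

\emph{Step 3.} Let $P$ be real, and $Y_P=(L^0(P)+\sigma)^{1/2}$. The argument of Step 2 shows that the spectrum of $L^0(P)$ lies in $\{0\}\cup[3\sigma/4,\infty)$. Thus $\|Y_PR^0Y_P\|\leq C$. By Lemma~\ref{l:soft}, with $\tau$ in place of $\sigma$ and $b\leq r$,
$$
\|Y_P^{-1}W(P)Y_P^{-1}\|\leq C\big(\tau(\tau+r^2)/\sigma\big)^{1/2}+C\tau^2/\sigma\leq C\tau^{\gamma/4}.
$$
Since $c\sigma Y^2\leq Y_P^2\leq CY^2$, it follows that
$$
\|G(P)^m\|\leq C\sigma^{-1/2}(C\tau^{\gamma/4})^m\leq1/4
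$$
for a fixed large $m$ and small $\sigma$. Now $r=\sigma^{\gamma/(1+\gamma/2)}$ and $\gamma'>\gamma/(1+\gamma/2)$. Lemma~\ref{l:two} therefore gives $\|G(P)^m\|\leq1/2$ for complex $|P|<2\sigma^{\gamma'}$. Hence
$$
(1+G)^{-1}=\big(1-(-G)^m\big)^{-1}\sum_{j=0}^{m-1}(-G)^j
$$
is tame there. So is $(L^0+W+z)^{-1}=Y^{-1}(1+G)^{-1}YR^0$, as required in Step 1.
\end{proof}

Fix a small $\gamma>0$ and put $r=\sigma^\gamma$. Apply Lemma~\ref{l:an} with exponent $\gamma/3$. The eigenprojection $\Pp(P)$ has norm $1$ for real $P$. By Lemma~\ref{l:two} it has norm at most $2$ for $|P|<\sigma^{\gamma/2}$. Hence
$$
\Phi_\sigma(P)=\langle\Phi_\sigma(0)|\Pp(P)\Phi_\sigma(0)\rangle^{-1/2}\,\Pp(P)\Phi_\sigma(0)
$$
is analytic and bounded for $|P|<3r$. For real $P$ it is a normalized ground state. We take its $n$-photon wave functions to be real, which is possible because $g$ is real. Cauchy's estimate gives, for $n\geq1$,
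\begin{equation}\label{der}
\|\nabla^n\Phi_\sigma(P)\|+|\nabla^nE_\sigma(P)|\leq C_nr^{-n}\qquad\text{for }|P|\leq2r .
\end{equation}
We write $X\lesssim Y$ if $|X|\leq Cr^{-N}Y$ with $N$ independent of $\gamma$. Such a factor is an arbitrarily small power of $1/\sigma$.

All momenta are real from now on. Let $L=H_P^\sigma-E_\sigma(P)$ and $J=\nabla_PH_P^\sigma$. Differentiating the eigenvalue equation gives
\begin{equation}\label{fh}
J_j\Phi_\sigma=(\partial_jE_\sigma)\Phi_\sigma-L\,\partial_j\Phi_\sigma,\qquad
\langle\partial_j\Phi_\sigma|L\,\partial_j\Phi_\sigma\rangle=1-\tfrac12\partial_j^2E_\sigma .
\end{equation}
By rotation invariance we can write
\begin{gather*}
E_\sigma(P)=E_\sigma(0)+D_\sigma P^2+\beta_\sigma|P|^4+\dots,\\
\langle\partial_i\Phi_\sigma(0)|\partial_j\Phi_\sigma(0)\rangle=n_\sigma\delta_{ij}.
\end{gather*}

For $\sigma/2\leq\sigma'\leq\sigma$ and $|P|\le b_0$, Lemma~\ref{l:soft} gives $|E_{\sigma'}(P)-E_\sigma(P)|\leq C\sigma$. By Lemmas~\ref{l:two} and~\ref{l:an}, the Taylor coefficients of order $n$ of these two functions differ by $O(\sigma r^{-n})$. Summing over dyadic scales, we see that each coefficient converges as $\sigma\to0$, with error $O(\sigma^{1/2})$. Also $|E(P)-E_\sigma(P)|\leq C\sigma$. Taking $\sigma=|P|^{2n}$ and $\gamma$ small, we obtain the expansion of $E(P)$ in Theorem~\ref{t2} with error $O(|P|^n)$, for any $n$. In particular,
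\begin{equation}\label{beta}
D_\sigma=D+O(\sigma^{1/2}),\qquad\beta_\sigma=\beta+O(\sigma^{1/2}).
\end{equation}
To go further we need the effect of a shell of photons to second order.

\begin{lem}\label{l:2nd}
In the setting of Lemma~\ref{l:soft}, let $S=\{\sigma'\leq|k|<\sigma\}$ with $\eps=\sigma/\sqrt{\sigma'}$ small. Suppose that $K$ has a unique normalized ground state $\Psi$, with energy $b^2\leq\sigma$ and a gap of at least $c\sigma'$. Put $L=K-b^2$. Then the ground state energy of $L^0+W$ is
$$
\kappa\int_{\sigma'}^\sigma\sum_j\Big(1-\langle J_j\Psi|(L+\omega)^{-1}J_j\Psi\rangle\Big)\,\omega\,d\omega+O(\eps\sigma^2),
$$
and its normalized ground state is, up to a phase,
$$
\Psi\otimes\Omega-\int_S(L+|k|)^{-1}g(k)\cdot J\Psi\otimes a_k^\dagger\Omega\,dk+O(\eps^2).
$$
\end{lem}

\begin{proof}
The operator $L^0$ has the ground state $\Psi\otimes\Omega$ and a gap of at least $c\sigma'$. By Lemma~\ref{l:soft}, $W_1$ and $W_2$ have form bounds $C\eps$ and $C\eps^2$ relative to $L^0+\sigma'$. Thus $L^0+zW_1+z^2W_2$ has an analytic eigenvalue of size $O(\sigma')$, and a bounded analytic eigenvector, for $|z|\leq c/\eps$. At $z=1$, the second order energy is therefore correct up to $O(\sigma'\eps^3)=O(\eps\sigma^2)$, and the first order vector up to $O(\eps^2)$.

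Using $k\cdot g(k)=0$ and (\ref{ang}), we get the stated formulas, except that the denominator is $L+\omega-k\cdot J+k^2$, with $\omega=|k|$. By (\ref{vel}) with $s=\sigma$,
$$
\pm k\cdot J\leq2\sqrt\sigma\,(L+\omega),\qquad\|(L+\omega)^{-1/2}J_j\Psi\|^2\leq4\sigma/\omega .
$$
Dropping $-k\cdot J+k^2$ thus changes the energy by at most $C\sigma^{5/2}\leq C\eps\sigma^2$. It changes the vector by at most $C\sigma\sqrt{\ln(\sigma/\sigma')}\leq C\eps^2$.
\end{proof}

\begin{lem}\label{l:flow}
There is a constant $\Lambda_*>0$ such that
\begin{align*}
E_\sigma(0)&=E(0)-\tfrac32\kappa D\sigma^2+O(\sigma^{5/2}),\\
D_\sigma&=D+4\kappa D^2\sigma+O(\sigma^{3/2}),\\
n_\sigma&=4\kappa D^2\ln(\Lambda_*/\sigma)+O(\sigma^{1/3}).
\end{align*}
\end{lem}

\begin{proof}
Let $\sigma/2\leq\sigma'\leq\sigma$ and $P^2\leq\sigma$. Apply Lemma~\ref{l:2nd} to $K=H_P^\sigma-E_\sigma(0)$. Note that $0\leq L-L^2/(L+\omega)\leq\omega$. With (\ref{der})--(\ref{beta}), this gives
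$$
E_{\sigma'}(P)-E_\sigma(P)=\kappa\int_{\sigma'}^\sigma\big(3D\omega-4D^2P^2\big)\,d\omega+O(\sigma^{5/2}).
$$
Evaluate this at $P=0$ and at $P^2=\sigma$, and sum over dyadic scales. The first two formulas follow.

By (\ref{fh}) and (\ref{der}), $(L+\omega)^{-1}J_j\Phi_\sigma(P)$ differs from $2DP_j\Phi_\sigma(0)/\omega$ by a vector of norm $\lesssim1$. Since $\int_S|g|^2\leq C\sigma^2$, Lemma~\ref{l:2nd} gives, for a suitable sign of $\Phi_{\sigma'}$,
$$
\big\|\Phi_{\sigma'}(P)-\Phi_\sigma(P)\otimes\Omega+2D\,\Phi_\sigma(0)\otimes a^\dagger(1_SP\cdot g/\omega)\Omega\big\|\lesssim\sigma .
$$
Take the difference quotient between $P=0$ and $P=(\sqrt\sigma,0,0)$. By (\ref{der}),
$$
\big\|\partial_1\Phi_{\sigma'}(0)-\partial_1\Phi_\sigma(0)\otimes\Omega+2D\,\Phi_\sigma(0)\otimes a^\dagger(1_Sg_1/\omega)\Omega\big\|\lesssim\sqrt\sigma .
$$
The last two vectors are orthogonal. Hence $n_{\sigma'}=n_\sigma+4\kappa D^2\ln(\sigma/\sigma')+O(\sigma^{1/3})$. So $n_\sigma+4\kappa D^2\ln\sigma$ converges at the stated rate, and its limit defines $\Lambda_*$.
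\end{proof}

\section{The Lamb Shift}\label{sec:lamb}

We now prove (\ref{bethe}). The atomic frequencies are of order $\lambda^2$. We place one cut-off on either side of them,
$$
\sigma=\lambda^{9/5},\qquad\sigma'=\lambda^{11/5}.
$$
By Lemma~\ref{l:soft} with $b=0$, the photons below $\sigma'$ change $E_V(\lambda)$ only by $O(\sigma'^2)=O(\lambda^{22/5})$. Those above $\sigma$ follow the electron adiabatically, and we treat them first. Those in between are then added by Lemma~\ref{l:2nd}.

\medskip
\emph{Step 1. A spectral gap.} On $L^2(\R^3)\otimes\F_\sigma$ let
$$
T=\lambda^{-2}\big(H^\sigma_{\lambda p}-E_\sigma(0)\big),\qquad t(p)=\lambda^{-2}\delta_\sigma(\lambda p),\qquad e=\infspec(T+V).
$$
We use the norms $\|\xi\|_\pm=\|(T+1)^{\pm1/2}\xi\|$. The bound (\ref{low}) holds for $\delta_\sigma$, uniformly in $\sigma$. This follows from Taylor's formula for $P^2\leq\sigma$, and from (\ref{cmp2}) otherwise. Hence (\ref{Vb}) holds for the present $T$.

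For $|p|\leq\lambda^{-1/2}$ we have $T\geq t(p)\geq(D-o(1))p^2$. By (\ref{vel}) and (\ref{gap}), we also have $T\geq c\lambda^{-1/5}(1-\Pp(0))-p^2$. Use a convex combination of these bounds in the proof of (\ref{split}). We obtain (\ref{split}) with the additional term $c\eps\lambda^{-1/5}(1-\Pp(0))$ in the first bracket. The second min-max value of $T+V$ is therefore at least that of $h$, up to $o(1)$. Since $\Ee$ is a simple isolated eigenvalue of $h$, this value exceeds $\Ee+c$.

\medskip
\emph{Step 2. Dressed states.} In momentum space $V$ is a convolution whose kernel is bounded by $C|p-p'|^{-2}$. We take $\psi$ real, so that $p_j\psi\perp\psi$. With $\langle p\rangle=(1+p^2)^{1/2}$, the functions $f=\psi$ and $f=(h-\Ee+\nu)^{-1}p_j\psi$ satisfy
\begin{equation}\label{dec}
|\hat f(p)|\leq C\langle p\rangle^{-4},
\end{equation}
uniformly in $\nu>0$. Indeed, treating $\psi$ first, they are bounded in $H^2$ and obey
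$$
|\hat f|\leq C\langle p\rangle^{-2}\big(\langle p\rangle^{-3}+|p|^{-2}*|\hat f|\big).
$$
The Hardy--Littlewood--Sobolev inequality gives $\hat f\in L^1\cap L^6$, so the convolution is bounded. Iteration then gives the decay rates $\langle p\rangle^{-2}$, $\langle p\rangle^{-3}$, $\langle p\rangle^{-7/2}$ and $\langle p\rangle^{-4}$.

Let $0\le\chi\le1$ be smooth, equal to $1$ on the unit ball and supported in the ball of radius $2$. Define $\varphi(P)=\chi(P/r)\Phi_\sigma(P)$ and, in momentum space,
$$
(If)(p)=\hat f(p)\,\varphi(\lambda p).
$$
For $|P|\leq r$ we have $\langle\varphi(P)|\nabla\varphi(P)\rangle=0$. For such $P$ and all $P'$, Taylor's formula and (\ref{der}) give
\begin{equation}\label{over}
\langle\varphi(P)|\varphi(P')-\varphi(P)\rangle+\tfrac12n_\sigma|P-P'|^2\lesssim|P-P'|^2\min\{1,|P|+|P'|\}.
\end{equation}
Consider the remainder
$$
\Rr f=(T+V)If-Ihf=I(t-Dp^2)f+(VI-IV)f .
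$$
We claim that (\ref{dec}) implies
\begin{equation}\label{res}
\|\Rr f\|_-^2\lesssim\lambda^{21/10}.
\end{equation}
The first term of $\Rr f$ is supported in $|p|\leq2r/\lambda$, where $T\geq cp^2$. It is pointwise $\lesssim\sigma\langle p\rangle^{-2}+\lambda^2$, so it contributes $\lesssim\lambda^3$. The kernel of $VI-IV$ is that of $V$ times $\varphi(\lambda p')-\varphi(\lambda p)$. We split $(VI-IV)f$ into three parts.
\begin{itemize}
\item For $|p|>r/\lambda$ it is bounded by $C|p|^{-2}$, and $T\geq c(r/\lambda)^2$. This contributes $\lesssim\lambda^3$.
\item For $|p|\leq r/\lambda$, its component along $\Phi_\sigma(\lambda p)$ is $\lesssim\lambda^2$, by (\ref{over}). This also contributes $\lesssim\lambda^3$.
\item For $|p|\leq r/\lambda$, the orthogonal component is $\lesssim\lambda\langle p\rangle^{-1}$, by (\ref{der}). On it $T\geq c(p^2+\lambda^{-1/5})$, by the gap in Lemma~\ref{l:an}. The contribution is $\lesssim\lambda^2\int|p|^{-2}(p^2+\lambda^{-1/5})^{-1}dp=C\lambda^{21/10}$.
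\end{itemize}
This proves (\ref{res}).

In the same way, the Taylor expansion of $t$, together with (\ref{dec}) and (\ref{over}), gives
$$
\langle I\psi|\Rr\psi\rangle=(D_\sigma-D)\|p\psi\|^2+\lambda^2\beta_\sigma\|p^2\psi\|^2+\tfrac12\lambda^2n_\sigma\langle\psi|(\Delta V)\psi\rangle
$$
up to an error $\lesssim\lambda^3\ln(1/\lambda)$. Here we used that the kernel of $\Delta V$ is $-|p-p'|^2$ times that of $V$. Let $dm(y)$ be the sum over $j$ of the spectral measures of $h-\Ee$ in the vectors $p_j\psi$. It is supported away from $0$, and
$$
\int dm=\|p\psi\|^2,\qquad\int y\,dm=\tfrac12\langle\psi|(\Delta V)\psi\rangle .
$$
The second identity is the usual sum rule; in momentum space all its integrals converge absolutely. Moreover, $\int y^{1+s}dm<\infty$ for $0<s<1/2$, because $p_j\psi\in H^{1+s}$ by (\ref{dec}) and $h$ has domain $H^2$.

The trial state $I\psi$ shows that $e\leq\Ee+o(1)$. By Step 1, $e$ is a simple eigenvalue with a gap of order one. Let $\Psi$ be its normalized eigenvector, and write $I\psi=a\Psi+\Theta$ with $a\geq0$ and $\Theta\perp\Psi$. By Step 1 and (\ref{Vb}),
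$$
c\|\Theta\|_+^2\leq\langle\Theta|(T+V-\Ee)\Theta\rangle=\langle\Theta|\Rr\psi\rangle .
$$
Hence $\|\Theta\|_+\leq C\|\Rr\psi\|_-$. Since $1-\|I\psi\|^2\lesssim\lambda^5$, we get $1-a^2\lesssim\lambda^2$ and $\|\Psi-I\psi\|_+\lesssim\lambda$. Finally, $\langle I\psi|\Rr\psi\rangle=a^2(e-\Ee)+\langle\Theta|\Rr\psi\rangle$. With (\ref{beta}) and Lemma~\ref{l:flow}, we conclude that
\begin{equation}\label{hard}
e=\Ee+\lambda^2\beta\|p^2\psi\|^2+4\kappa D^2\int\Big(\sigma+\lambda^2y\ln\frac{\Lambda_*}\sigma\Big)dm(y)
\end{equation}
up to an error $\lesssim\lambda^{21/10}$.

\medskip
\emph{Step 3. The photons between $\sigma'$ and $\sigma$.} Let $\hat L=T+V-e$ and $\hat J_j=\partial T/\partial p_j$. We apply Lemma~\ref{l:2nd} with $K=\lambda^2\hat L$, $J=\lambda\hat J$ and $b=0$. It shows that these photons add the energy
\begin{equation}\label{soft}
\kappa\lambda^4\int_{\lambda^{1/5}}^{\lambda^{-1/5}}\sum_j\Big(1-\langle\hat J_j\Psi|(\hat L+\nu)^{-1}\hat J_j\Psi\rangle\Big)\,\nu\,d\nu+O(\lambda^{43/10}).
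\end{equation}
To evaluate this, put
$$
f=2D(h-\Ee+\nu)^{-1}p_j\psi,\qquad Z(p)=\lambda\,\hat\psi(p)\,\chi(\lambda p/r)\,(\partial_j\Phi_\sigma)(\lambda p).
$$
By (\ref{fh}), (\ref{der}) and Lemma~\ref{l:flow},
\begin{equation}\label{JI}
\hat J_jI\psi=I(\partial_jt)\psi-(T-t)Z,\qquad\langle Z|(T-t)Z\rangle-(1-D)\lesssim\lambda .
\end{equation}
We also have $\|Z\|_{H^2}\lesssim\lambda$ and $\|I(\partial_jt-2Dp_j)\psi\|\lesssim\lambda$. For $\nu$ in the range of (\ref{soft}) it follows that
$$
\|(\hat L+\nu)Z-(T-t)Z\|=\|(t+V-e+\nu)Z\|\lesssim\lambda^{4/5}.
$$
By (\ref{res}) and (\ref{hard}), $\|(\hat L+\nu)If-2DIp_j\psi\|_-\lesssim\lambda$. By (\ref{vel}), $\|\hat J_j\xi\|_-\leq\|\xi\|_+$. Altogether,
$$
\|\hat J_j\Psi-(\hat L+\nu)(If-Z)\|_-\lesssim\lambda^{4/5},\qquad\|If-Z\|_+\leq C .
$$
Moreover, $\|(\hat L+\nu)^{-1}\xi\|_+\leq C\lambda^{-1/5}\|\xi\|_-$ by (\ref{Vb}). Up to errors $\lesssim\lambda^{3/5}$, we therefore have
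\begin{align*}
\langle\hat J_j\Psi|(\hat L+\nu)^{-1}\hat J_j\Psi\rangle&=\langle\hat J_jI\psi|If-Z\rangle\\
&=4D^2\langle p_j\psi|(h-\Ee+\nu)^{-1}p_j\psi\rangle+1-D .
\end{align*}
The last step uses (\ref{JI}) and the fact that $Z(p)\perp\Phi_\sigma(\lambda p)$.

Insert this into (\ref{soft}), and extend the integral down to $\nu=0$. Up to an error $\lesssim\lambda^{21/5}$, the result is
\begin{equation}\label{soft2}
\tfrac32\kappa D\sigma^2-4\kappa D^2\int\Big(\sigma-\lambda^2y\ln\Big(1+\frac\sigma{\lambda^2y}\Big)\Big)\lambda^2\,dm(y).
\end{equation}
Since $\int y^{1+s}dm<\infty$, omitting the $1$ in the logarithm costs $O(\lambda^{4+s/5})$ for any $s<1/2$.

Up to the errors listed, $E_V(\lambda)$ is the sum of $E_\sigma(0)$, $\lambda^2e$ and (\ref{soft2}). By Lemma~\ref{l:flow}, the first term of (\ref{soft2}) turns $E_\sigma(0)$ into $E(0)+O(\lambda^{9/2})$. The terms linear in $\sigma$ from (\ref{hard}) and (\ref{soft2}) cancel. The two logarithms add up to $\ln(\Lambda_*/\lambda^2y)$, with the coefficient $4\kappa D^2=2\alpha/(3\pi M^2)$. Given $\eta<1/10$, all errors are $O(\lambda^{4+\eta})$ once $\gamma$ is small enough. This proves (\ref{bethe}).

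\section{Outlook and Open Problems}\label{sec:end}

Several natural questions are not answered by our results.

$\bullet$ Spin. Lemma~\ref{l:pos} rests on a positivity that the Pauli term destroys. To include that term at all couplings by our method, one would first need to know that $E(P)\geq E(0)$, and that the ground state at $P=0$ is only doubly degenerate.

$\bullet$ Excited levels. These become resonances, and we expect their real parts to be given by the analogue of (\ref{bethe}) for all $\alpha$. Our arguments in Section~\ref{sec:lamb} apply only to the ground state.

$\bullet$ The constants. The finiteness of $M$ comes from a compactness argument. We obtain no bounds on $M$, $\beta$ or $\Lambda_*$ for large $\alpha$ or $\Lambda$, nor on the range of $\lambda$ in which (\ref{bethe}) is accurate. Lower bounds on $M$ are given in \cite{Fu}.

$\bullet$ The remainder. The exponent $1/10$ in Theorem~\ref{t2} reflects our choice of $\sigma$ and $\sigma'$. For the Coulomb potential we expect the next term to be of order $\lambda^5$.

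\end{document}
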